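\documentclass[11pt]{amsart}

\usepackage[top=25mm, bottom=25mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Random walks of infinite entropy on convergence groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-elementary convergence group acting minimally on a compact metrizable space $M$, and let $\mu$ be a generating measure on $G$. We prove that $M$, with the hitting measure, is the Poisson boundary of $(G,\mu)$ whenever $\log\log(1/\mu)$ has integrable positive part, a condition exponentially weaker than finite entropy. If $G$ is finitely generated, a finite logarithmic moment is also enough on its own. Both statements follow from an integral test on the tail of $\mu$, which applies as well to actions on hyperbolic spaces with a WPD element. The test is optimal: any tail bound which fails it is satisfied by a measure on the free group whose Poisson boundary is larger than the Gromov boundary.
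\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a countable group $G$, and let $g_1,g_2,\ldots$ be independent elements with law $\mu$. The products
$$w_n:=g_1g_2\cdots g_n$$
form the random walk driven by $\mu$, and its behaviour at infinity is described by a measure space, the \emph{Poisson boundary} of $(G,\mu)$. When the walk converges to a geometric boundary of $G$, the limit point may or may not carry all of this information. In this paper we determine how heavy the tail of $\mu$ has to be before information can be lost.

For a non-elementary hyperbolic group, Kaimanovich \cite{Kaimanovich} identified the Poisson boundary with the Gromov boundary when $\mu$ has finite entropy and finite logarithmic moment. Under the same two assumptions, Maher and Tiozzo \cite{MT2} treated actions on hyperbolic spaces with a WPD element. Azemar \cite[Theorem 1.2]{Azemar} combined their theorem with a construction of Sun \cite{Sun} to show that, for a finitely generated convergence group on a compactum $M$, the Poisson boundary is $M$ with its stationary measure $\nu$. Chawla, Forghani, Frisch and Tiozzo \cite{CFFT} then proved that for WPD actions finite entropy is enough. Through the comparison of boundaries in \cite{Azemar}, their result also applies to convergence groups, and as far as we know it is the best available general result for these classes of groups. On free \emph{semigroups} more is known: a finite logarithmic moment suffices, by work of Forghani and Kaimanovich reported in \cite{FT1}, and Forghani and Tiozzo \cite{FT1} give further conditions specific to that setting. On the other hand, Chawla and Frisch \cite{CF} showed that some hypothesis is needed, by constructing a measure on the free group $\F$ whose Poisson boundary is strictly larger than $\partial\F$. We refer to \cite{Kaimanovich2} for other phenomena caused by infinite entropy.

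We show that the identification holds far beyond finite entropy. A measure is called \emph{generating} if its support generates $G$ as a semigroup.

\begin{theorem}\label{theo:simple}
Let $G$ be a non-elementary, minimal convergence group on a compact metrizable space $M$, let $\mu$ be a generating measure on $G$, and let $\nu$ be the $\mu$-stationary measure on $M$. Assume one of the following:
\begin{enumerate}
\item $\sum_{g}\mu(g)\log\big(1+\log\frac{1}{\mu(g)}\big)<\infty$;
\item $G$ is finitely generated and $\sum_g\mu(g)\log(1+|g|)<\infty$, where $|g|$ is the word length.
\end{enumerate}
Then $(M,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

For example, weights proportional to $1/(j\log j\,(\log\log j)^3)$, $j\ge 3$, satisfy (1) and have infinite entropy, and they may be placed on the elements of $G$ in any order.

Theorem \ref{theo:simple} is a case of a more precise statement. For a non-increasing function $\varphi:[0,\infty)\to[0,1]$ tending to $0$, consider the condition
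\begin{equation}\label{eq:test}
\int_1^\infty e^{-\alpha t\varphi(t)}\,\frac{dt}{t}=\infty\qquad\text{for every }\alpha>0.
\end{equation}
Let $Z:G\to[0,\infty]$ be finite on $\supp\mu$. We say that $Z$ is \emph{slow} for $\mu$ if $\varphi(t)=\mu\{Z>e^t\}$ satisfies \eqref{eq:test}, and that $Z$ is \emph{temperate} if there is $C$ with $\#\{Z\le s\}\le e^{C(s+1)}$ for all $s\ge0$. The function $\log(1/\mu)$ is temperate, and so is the word length of a finitely generated group.

\begin{theorem}\label{theo:main}
Let $G$ be a non-elementary, minimal convergence group on a compact metrizable space $M$, and let $\mu$ be a generating measure on $G$. If some temperate function is slow for $\mu$, then $(M,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

Our next result says that \eqref{eq:test} cannot be replaced by any weaker condition on the tail.

\begin{theorem}\label{theo:sharp}
Let $\varphi:[0,\infty)\to[0,1]$ be non-increasing and tend to $0$, and assume that \eqref{eq:test} fails. Then there is a generating measure $\mu$ on $\F$ such that
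$$\mu\{g:|g|>e^t\}\le\varphi(t)\qquad\text{and}\qquad\mu\Big\{g:\log\tfrac1{\mu(g)}>e^t\Big\}\le\varphi(t)$$
for all large $t$, and such that $\partial\F$ with the hitting measure is not the Poisson boundary of $(\F,\mu)$.
\end{theorem}

Condition \eqref{eq:test} holds if $t\varphi(t)=o(\log\log t)$, and fails if $t\varphi(t)\ge c\log\log t$ for some $c>0$ and all large $t$. In particular, Theorem \ref{theo:simple} becomes false if the outer logarithm in (1), or the logarithm in (2), is raised to a power smaller than $1$. We prove optimality only on $\F$, and we do not claim that slowness is necessary for an individual measure.

The proof of Theorem \ref{theo:main} also gives the following extension of the theorems of \cite{MT2} and \cite{CFFT}.

\begin{theorem}\label{theo:wpd}
Let $G$ be a countable group acting by isometries on a geodesic hyperbolic space $X$ with basepoint $o$. Let $\mu$ be a non-elementary measure such that the semigroup generated by its support contains a WPD element. If either some temperate function or the function $g\mapsto d(o,go)$ is slow for $\mu$, then $\partial X$ with the hitting measure is the Poisson boundary of $(G,\mu)$.
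\end{theorem}

The main ingredient is a counting lemma. Given a finite set $A\subset G$, we choose for each $g\in A$ a subset of $M$ of definite $g\nu$-measure, in such a way that each point of $M$ lies in only $O(\log\#A)$ of the chosen sets. On a tree, one chooses at each vertex the branch carrying the least weight. The idea comes from the heavy path decomposition of Sleator and Tarjan \cite{ST}. Thus, if $w_n$ is known to lie in $A$, then with definite probability the limit point confines $w_n$ to $O(\log\#A)$ candidates. A version of Kaimanovich's criterion \cite{Kaimanovich} needs only subexponentially many candidates, and this accounts for the second logarithm in Theorem \ref{theo:simple}. The argument uses neither strips nor pivots, and for convergence groups it needs no hyperbolic space, so it also gives a short proof of the finite entropy case.

For Theorem \ref{theo:sharp} we follow Chawla and Frisch \cite{CF} in mixing measures which all have the same stationary measure. As in \cite{CF}, and earlier in \cite{FHTV,EK}, the largest step taken so far plays the main role. To reach the exact threshold we replace their choice of stopping times by a random one, and analyse it by counting paths.

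We prove Theorems \ref{theo:simple}, \ref{theo:main} and \ref{theo:wpd} in Section \ref{sect:main}, and Theorem \ref{theo:sharp} in Section \ref{sect:sharp}. In Section \ref{sect:applications} we deduce that $M$ is the Poisson boundary for a generic measure on $G$.

\section{Preliminaries}

\subsection{Random walks}\label{sect:walks}
Let $\Omega=G^\N$ be the space of increments, with the measure $\P=\mu^{\N}$ and the shift $\theta$. We write $\Gamma_\mu$ for the semigroup generated by $\supp\mu$. A measurable set of paths $(w_n)$ is \emph{invariant} if membership in it is unaffected by deleting initial terms of the path. The Poisson boundary is a measurable $G$-space $(\Pi,\lambda)$ together with a map $b:\Omega\to\Pi$, of law $\lambda$, which generates the $\sigma$-algebra of invariant events modulo null sets and satisfies $b=w_n\,(b\circ\theta^n)$. A \emph{$\mu$-boundary} $(B,\nu)$ is the image of $(\Pi,\lambda)$ under an equivariant measurable map $\pi$, and we write $\xi=\pi(b)$. It is the Poisson boundary precisely when every invariant event agrees almost surely with an event defined by $\xi$. Equivalently, every bounded $\mu$-harmonic function on $\Gamma_\mu\cup\{e\}$ has the form $g\mapsto\int F\,d(g\nu)$ with $F\in L^\infty(B,\nu)$. See \cite{Kaimanovich} for these notions.

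Since $\xi=w_n\,(\xi\circ\theta^n)$, the law of $\xi$ given $g_1,\ldots,g_n$ is $w_n\nu$. Hence $\nu=\sum_g\mu^{*n}(g)\,g\nu$, and for $g\in\Gamma_\mu$ the density $\rho_g:=d(g\nu)/d\nu$ exists. It follows that
\begin{equation}\label{eq:conditional}
\P(g_1=s_1,\ldots,g_n=s_n\mid\xi)=\mu(s_1)\cdots\mu(s_n)\,\rho_{s_1\cdots s_n}(\xi),
\end{equation}
and so $\P(w_n=g\mid\xi)=\mu^{*n}(g)\rho_g(\xi)$. By the chain rule for densities, almost surely
\begin{equation}\label{eq:cocycle}
\rho_{w_n}(\xi)=\prod_{i=1}^n\rho_{g_i}(\xi\circ\theta^{i-1})>0.
\end{equation}
None of this requires an assumption on the entropy.

\subsection{Convergence groups}
Let $G$ act by homeomorphisms on a compact metrizable space $M$. Following Gehring and Martin \cite{GM}, we call $G$ a \emph{convergence group} on $M$ if each sequence of distinct elements has a subsequence which, for some $p,q\in M$, converges to $q$ uniformly on compact subsets of $M\setminus\{p\}$. The action is \emph{non-elementary} if no set of one or two points is invariant, and \emph{minimal} if every orbit is dense. We will use the following result, from \cite[Section 9]{GGPY} and \cite[Theorem 1.1]{Azemar}.

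\begin{theorem}[Gekhtman, Gerasimov, Potyagailo and Yang; Azemar]\label{theo:convergence}
If the action is non-elementary and minimal and $\mu$ is generating, then there is a unique $\mu$-stationary probability measure $\nu$ on $M$. It is non-atomic, and $(M,\nu)$ is a $\mu$-boundary. The point $\xi$ is the almost sure limit of $w_n$ in a compactification $G\cup M$.
\end{theorem}

\subsection{Hyperbolic spaces}
This subsection is needed only for Theorem \ref{theo:wpd}. Let $G$ act by isometries on a geodesic hyperbolic space $X$, and in this context write $|g|=d(o,go)$. The Gromov product $(x\cdot y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$ extends to $X\cup\partial X$ by taking the supremum of the lower limits along representing sequences. It changes by at most $d(p,p')$ when $p$ is replaced by $p'$, and there is $\delta$ such that
\begin{align}
(x\cdot y)_o&\ge\min\{(x\cdot z)_o,(z\cdot y)_o\}-\delta&&\text{for }x,y,z\in X\cup\partial X,\label{eq:hyp}\\
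|g|&\le(g^{-1}o\cdot\zeta)_o+(go\cdot g\zeta)_o&&\text{for }g\in G,\ \zeta\in\partial X.\label{eq:sum}
\end{align}
We give $\partial X$ a visual metric, that is, a metric comparable to $e^{-\varepsilon(\zeta\cdot\zeta')_o}$ for some $\varepsilon>0$. For these facts see \cite[Chapter III.H]{BH} and \cite{Vaisala}.

A loxodromic element $h$ has two fixed points $h^\pm\in\partial X$, and $h^n\zeta\to h^+$ for all $\zeta\ne h^-$. It is \emph{WPD} \cite{BF} if for every $\epsilon>0$ there is $K\in\N$ such that only finitely many $f\in G$ move both $o$ and $h^Ko$ by less than $\epsilon$. The measure $\mu$ is \emph{non-elementary} if $\Gamma_\mu$ contains two loxodromic elements with no common fixed point. In that case, by Maher and Tiozzo \cite[Theorem 1.1]{MT1}, $w_no$ converges almost surely to a point $\xi\in\partial X$, and the law $\nu$ of $\xi$ is non-atomic. Thus $(\partial X,\nu)$ is a $\mu$-boundary. The separability of $X$ assumed in \cite{MT1} is not needed for countable groups, see \cite[Remark 4]{GST}.

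\subsection{Slow functions}
Given $\varphi$, put $y_k=2^k\varphi(2^k)$. For $2^k\le t\le2^{k+1}$ we have $y_{k+1}/2\le t\varphi(t)\le2y_k$, so \eqref{eq:test} is equivalent to
\begin{equation}\label{eq:series}
\sum_ke^{-\alpha y_k}=\infty\qquad\text{for every }\alpha>0.
\end{equation}
This is an instance of the classical tests of Barndorff-Nielsen \cite{BN} and Klass \cite{Klass} for the minimal growth of partial maxima. We prove the consequence that we need.

\begin{lemma}\label{lemma:slow}
Let $Z$ be slow for $\mu$ and let $t>0$. With positive probability, there are infinitely many $n$ such that $Z(g_i)\le e^{tn}$ for all $i\le n$.
\end{lemma}
\begin{proof}
Fix an integer $\alpha\ge1/t$. Let $E_k$ be the event that $Z(g_i)\le\exp(2^k)$ for all $i\le\alpha2^k$, and let $P_k=\P(E_k)$. For large $k$ we have $P_k=(1-\varphi(2^k))^{\alpha2^k}\ge e^{-2\alpha y_k}$, so $S_N:=\sum_{k\le N}P_k\to\infty$. For $j<k$,
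$$\P(E_j\cap E_k)=P_jP_k^{1-2^{j-k}}\le eP_jP_k+P_j\exp(-2^{k-j-1}),$$
as one sees by distinguishing whether or not $P_k\ge\exp(-2^{k-j})$. Hence
$$\sum_{j,k\le N}\P(E_j\cap E_k)\le eS_N^2+O(S_N).$$
By the Kochen--Stone lemma \cite{KS}, infinitely many $E_k$ occur with probability at least $1/e$. When $E_k$ occurs, $n=\alpha2^k$ has the required property.
\end{proof}

\section{Random walks on convergence groups}\label{sect:main}

\subsection{A criterion for maximality}
We start with a version of Kaimanovich's criterion \cite[Section 4]{Kaimanovich} which does not assume finite entropy. We work directly with the ratio of the Radon--Nikodym derivatives on the two boundaries. A related approach through Furstenberg entropy can be found in \cite{FT2}.

\begin{proposition}\label{prop:criterion}
Let $(B,\nu)$ be a $\mu$-boundary and let $c>0$. Assume that for every $t>0$ there are a constant $C$, sets $A_n\subset G$, and measurable sets $U_{n,g}\subset B$ for $g\in A_n$, such that
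\begin{enumerate}
\item with positive probability, $w_n\in A_n$ for infinitely many $n$;
\item $g\nu(U_{n,g})\ge c$ for all $n$ and all $g\in A_n$;
\item each point of $B$ lies in $U_{n,g}$ for at most $Ce^{tn}$ elements $g\in A_n$.
\end{enumerate}
Then $(B,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{proposition}
\begin{proof}
Let $\tilde\rho_g=d(g\lambda)/d\lambda$ be the densities on the Poisson boundary, and set
$$R_n=\frac{\tilde\rho_{w_n}(b)}{\rho_{w_n}(\xi)}.$$
By \eqref{eq:cocycle}, $R_n=\prod_{i=0}^{n-1}R_1\circ\theta^i$. Moreover,
$$\E[1/R_1]=\sum_g\mu(g)\int_{\{\tilde\rho_g>0\}}\rho_g\circ\pi\,d\lambda\le1.$$
We have $\log x\ge1-1/x$, with equality only at $x=1$. Therefore $\Delta:=\E[\log R_1]$ is well defined in $[0,\infty]$, and it vanishes only if $R_1=1$ almost surely. By the ergodic theorem, $\frac1n\log R_n\to\Delta$ almost surely.

Suppose that $\Delta>0$. Choose $t>0$ with $2t<\Delta$, and take the corresponding sets. Write $p_n(g,\xi)=\mu^{*n}(g)\rho_g(\xi)$. Since $\mu^{*n}(g)\tilde\rho_g\le1$, we have $p_n(w_n,\xi)\le1/R_n$, so almost surely $p_n(w_n,\xi)\le e^{-2tn}$ for all large $n$. Let $E_n$ be the event that $w_n\in A_n$ and $\xi\in U_{n,w_n}$. Conditioning on $\xi$ and using (3), we obtain
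$$\P\big(E_n\cap\{p_n(w_n,\xi)\le e^{-2tn}\}\big)\le Ce^{tn}e^{-2tn}.$$
By the Borel--Cantelli lemma, almost surely only finitely many $E_n$ occur.

Now let $\tau$ be the first $n\ge N$ with $w_n\in A_n$. Given $g_1,\ldots,g_n$, the point $\xi$ has law $w_n\nu$, so (2) gives $\P(\{\tau=n\}\cap E_n)\ge c\,\P(\tau=n)$. Summing over $n$,
$$\P\Big(\bigcup_{n\ge N}E_n\Big)\ge c\,\P(w_n\in A_n\text{ for infinitely many }n).$$
The right side is positive and independent of $N$, which is a contradiction.

Hence $\Delta=0$, and $R_n=1$ almost surely for every $n$. For $g\in\Gamma_\mu$ this says that $\tilde\rho_g=\rho_g\circ\pi$ almost everywhere on $\{\tilde\rho_g>0\}$. Both functions have integral $1$, so they agree almost everywhere. By \eqref{eq:conditional}, $\P(E\mid b)=\P(E\mid\xi)$ for every cylinder $E\subset\Omega$, and so for every event $E$. Taking $E$ invariant shows that it agrees almost surely with an event defined by $\xi$.
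\end{proof}

\subsection{Forks}
The sets $U_{n,g}$ will be translates of three fixed sets, which play the part of three branches at a vertex of a tree.

\begin{definition}\label{def:fork}
Let $(B,\nu)$ be a $\mu$-boundary. A \emph{fork} consists of measurable sets $U_j\subset V_j\subset B$, for $j=1,2,3$, and a finite set $\Phi\subset G$. We require that the $V_j$ are pairwise disjoint, that $\nu(U_j)>0$, and that whenever $f\in G\setminus\Phi$ and $U_j\cap fU_k\ne\emptyset$,
\begin{equation}\label{eq:fork}
V_j\text{ contains two of }fV_1,fV_2,fV_3,\quad\text{or}\quad fV_k\text{ contains two of }V_1,V_2,V_3.
\end{equation}
\end{definition}

The following lemma is the main step of the paper.

\begin{lemma}\label{lemma:overlap}
Consider a fork, and let $c=\min_j\nu(U_j)$. For every finite non-empty set $A\subset G$ there is a map $j:A\to\{1,2,3\}$ such that each point of $B$ lies in $gU_{j(g)}$ for at most
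$$\#\Phi\cdot\Big(1+\log_2\frac{\#A}{c}\Big)$$
elements $g\in A$.
\end{lemma}
\begin{proof}
Consider the measure $\eta=\sum_{g\in A}g\nu$. For $g\in A$, let $j(g)$ be an index minimizing $\eta(gV_j)$, and let $m(g)$ be the minimum. Since $\eta\ge g\nu$, we have $c\le m(g)\le\#A$.

Suppose that $gU_{j(g)}$ meets $g'U_{j(g')}$, and that $f=g^{-1}g'$ is not in $\Phi$. Translate \eqref{eq:fork} by $g$. In the first case $gV_{j(g)}$ contains two of the disjoint sets $g'V_i$. Each has $\eta$-measure at least $m(g')$, so $m(g)\ge2m(g')$. In the second case we get $m(g')\ge2m(g)$ in the same way.

Fix $\zeta\in B$ and an integer $l\ge0$, and consider the elements $g\in A$ with $\zeta\in gU_{j(g)}$ and $2^lc\le m(g)<2^{l+1}c$. By the previous paragraph, any two of them satisfy $g^{-1}g'\in\Phi$, so there are at most $\#\Phi$ of them. At most $1+\log_2(\#A/c)$ values of $l$ occur.
\end{proof}

\begin{proposition}\label{prop:forkmaximal}
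If a $\mu$-boundary has a fork and some temperate function is slow for $\mu$, then it is the Poisson boundary.
\end{proposition}
\begin{proof}
Let $Z$ be temperate and slow, and fix $t>0$. Let $A_n$ be the set of products of $n$ elements of $\{Z\le e^{tn/2}\}$. Condition (1) of Proposition \ref{prop:criterion} holds by Lemma \ref{lemma:slow}. For $g\in A_n$, let $U_{n,g}=gU_{j(g)}$ be the set given by Lemma \ref{lemma:overlap} for $A=A_n$. Then $g\nu(U_{n,g})=\nu(U_{j(g)})\ge c$, which is (2). As $Z$ is temperate, $\log\#A_n\le Cn(e^{tn/2}+1)=O(e^{tn})$, and (3) follows.
\end{proof}

\subsection{The Poisson boundary of convergence groups}
It remains to find a fork. Suppose that $B$ is a metric space, and denote its open balls by $D(p,r)$. We say that $f\in G$ is \emph{$r$-contracting} if there are $p,q\in B$ with $f(B\setminus D(p,r))\subset D(q,r)$. In that case also $f^{-1}(B\setminus D(q,r))\subset D(p,r)$.

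\begin{lemma}\label{lemma:contracting}
Let $p_1,p_2,p_3\in B$ be at mutual distances at least $8r$. Let $V_j=D(p_j,3r)$ and $U_j\subset D(p_j,r)$. If $f$ is $r$-contracting and $U_j\cap fU_k\neq\emptyset$, then \eqref{eq:fork} holds.
\end{lemma}
\begin{proof}
A ball of radius $r$ meets at most one of the $V_i$. Take $x\in U_k$ with $fx\in U_j$. Either $fx\in D(q,r)$ or $x\in D(p,r)$. In the first case $D(q,r)\subset V_j$. Two of the $V_i$ miss $D(p,r)$, and their images under $f$ lie in $D(q,r)\subset V_j$. In the second case $D(p,r)\subset V_k$. Two of the $V_i$ miss $D(q,r)$, and their images under $f^{-1}$ lie in $D(p,r)\subset V_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Fix a metric on $M$. By Theorem \ref{theo:convergence}, $\nu$ is non-atomic, so its support contains three distinct points $p_1,p_2,p_3$. Choose $r>0$ such that their mutual distances are at least $8r$, and let $U_j=D(p_j,r)$ and $V_j=D(p_j,3r)$. Let $\Phi$ be the set of elements which are not $r$-contracting. It is finite, because by the convergence property every sequence of distinct elements contains an $r$-contracting one. By Lemma \ref{lemma:contracting} these sets form a fork, and Proposition \ref{prop:forkmaximal} applies.
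\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:simple}]
Take $Z=\log(1/\mu)$ in case (1) and $Z=|\cdot|$ in case (2). Then $Z$ is temperate and $\log(1+Z)$ is integrable. Hence $t\,\mu\{Z>e^t\}\to0$, so $Z$ is slow.
\end{proof}

\subsection{Actions with a WPD element}
We now work under the hypotheses of Theorem \ref{theo:wpd}, with $B=\partial X$, and we fix a WPD element $h\in\Gamma_\mu$. There may be infinitely many elements which are not $r$-contracting. They move $o$ a bounded distance, however, and the WPD property allows us to discard all but finitely many of them by shrinking the sets $U_j$.

\begin{lemma}\label{lemma:long}
For every $r>0$ there is $R$ such that every $f\in G$ with $|f|>R$ is $r$-contracting.
\end{lemma}
\begin{proof}
Let $S^\pm=\{\zeta\in\partial X:(f^{\pm1}o\cdot\zeta)_o\ge|f|/2\}$. By \eqref{eq:sum}, $f$ maps the complement of $S^-$ into $S^+$. By \eqref{eq:hyp}, two points of $S^+$, or two points of $S^-$, have Gromov product at least $|f|/2-\delta$. So each of these sets lies in a ball of radius $r$ once $|f|$ is large.
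\end{proof}

\begin{lemma}\label{lemma:short}
For every $R$ there is an open neighbourhood $W$ of $h^+$ in $\partial X$ such that only finitely many $f\in G$ satisfy $|f|\le R$ and $W\cap fW\ne\emptyset$.
\end{lemma}
\begin{proof}
By the Morse lemma there is $D_0$ such that $(h^Ko\cdot h^+)_o\ge|h^K|-D_0$ for all $K\ge0$. Take $K$ as in the definition of WPD, for $\epsilon=3R+2D_0+4\delta+1$, and write $y=h^Ko$. Choose $W$ so that $(\zeta\cdot h^+)_o\ge|h^K|$ on $W$. By \eqref{eq:hyp}, $(y\cdot\zeta)_o\ge|h^K|-D_0-\delta$ for all $\zeta\in W$.

Suppose that $|f|\le R$ and that $\zeta,f\zeta\in W$. Then $(fy\cdot f\zeta)_o\ge(y\cdot\zeta)_o-R$. Applying \eqref{eq:hyp} to $y$, $fy$ and $f\zeta$ gives $(y\cdot fy)_o\ge|h^K|-D_0-R-2\delta$. Therefore
$$d(y,fy)=|h^K|+d(o,fy)-2(y\cdot fy)_o\le3R+2D_0+4\delta<\epsilon.$$
Also $d(o,fo)<\epsilon$, so there are finitely many such $f$.
\end{proof}

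\begin{proof}[Proof of Theorem \ref{theo:wpd}]
Some loxodromic element of $\Gamma_\mu$ does not fix $h^+$. Taking its powers, we get $s_1,s_2,s_3\in\Gamma_\mu$ such that the points $p_j=s_jh^+$ are distinct. Choose $r$ and $V_j$ as in Lemma \ref{lemma:contracting}. The sets $V_1$ and $V_2$ are at positive distance, so there is $C_0$ with
\begin{equation}\label{eq:apart}
(\zeta\cdot\zeta')_o\le C_0-\delta\qquad\text{for all }\zeta\in V_1,\ \zeta'\in V_2.
\end{equation}
Take $R\ge2C_0+2\delta+2$ as in Lemma \ref{lemma:long}. Apply Lemma \ref{lemma:short} with $R+2\max_j|s_j|$ in place of $R$, and shrink $W$ so that $U_j:=s_jW\subset D(p_j,r)$. Let
$$\Phi=\{f\in G:|f|\le R\text{ and }U_j\cap fU_k\ne\emptyset\text{ for some }j,k\}.$$
This set is finite, by Lemma \ref{lemma:short} applied to the elements $s_j^{-1}fs_k$. Since $\nu$ is non-atomic, $\nu(h^{-n}W)\to1$. Thus $s_jh^n\nu(U_j)>0$ for large $n$, and as $s_jh^n\in\Gamma_\mu$ we get $\nu(U_j)>0$. By Lemmas \ref{lemma:contracting} and \ref{lemma:long} we have a fork, and Proposition \ref{prop:forkmaximal} settles the case of a temperate slow function.

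Assume now that $g\mapsto|g|$ is slow. By \eqref{eq:hyp} and \eqref{eq:apart}, for every $g\in G$ we can choose $j(g)\in\{1,2\}$ such that $(g^{-1}o\cdot\zeta)_o\le C_0$ for all $\zeta\in U_{j(g)}$. By \eqref{eq:sum}, every $\zeta\in gU_{j(g)}$ then satisfies $(go\cdot\zeta)_o\ge|g|-C_0$. Suppose that $gU_{j(g)}$ meets $g'U_{j(g')}$, and that $|g|$ and $|g'|$ lie in the same interval $[l,l+1)$. Then $(go\cdot g'o)_o\ge l-C_0-\delta$, so $d(go,g'o)\le2C_0+2\delta+2\le R$ and $g^{-1}g'\in\Phi$. Hence a point of $\partial X$ lies in $gU_{j(g)}$ for at most $\#\Phi\,(L+1)$ elements with $|g|\le L$. By Lemma \ref{lemma:slow}, Proposition \ref{prop:criterion} applies with $A_n=\{g:|g|\le ne^{tn/2}\}$ and $U_{n,g}=gU_{j(g)}$.
\end{proof}

\section{Optimality of the tail condition}\label{sect:sharp}

In this section $G=\F$, $|g|$ is the word length, and $\partial\F$ is the space of infinite reduced words. We fix $\varphi$ as in Theorem \ref{theo:sharp}. By \eqref{eq:series} there is $\alpha>0$ with $\sum_ke^{-\alpha y_k}<\infty$. In particular $y_k\to\infty$, and $\varphi$ is positive.

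Once the limit point is known, a typical path of length $n$ of the walk we construct will be one of $e^{O(n)}$ possibilities, while its longest step spreads it over a much larger region. As a result, typical paths which begin differently will not meet again.

\subsection{The measures}
Let $\nu$ be the uniform measure on $\partial\F$. Under $\nu$, each letter after the first is uniform among the three admissible ones, so a cylinder of length $r$ has measure at most $3^{-r}$. Let $\sigma_L$ be the uniform measure on the sphere of radius $L$ in $\F$. We have $\sigma_1*\nu=\nu$ and $\sigma_1*\sigma_L=\frac34\sigma_{L+1}+\frac14\sigma_{L-1}$ for $L\ge1$, so $\sigma_L*\nu=\nu$ for all $L\ge0$.

Put $L_k=2^{2^k-1}$, so that $L_0=1$ and $L_k=2L_{k-1}^2$. A \emph{table} is a function $\ell$ which assigns to each word $u$ of length $L_k$, for each $k\ge0$, a number $\ell(u)\in\{0,\ldots,L_k-1\}$. A \emph{step of type $k$} is a product $uv$, where $u$ has law $\sigma_{L_k}$ and, given $u$, the word $v$ has law $\sigma_{\ell(u)}$. We denote its law by $\mu_{k,\ell}$. Then $\mu_{k,\ell}*\nu=\nu$ and $\mu_{0,\ell}=\sigma_1$, and a step of type $k$ has length less than $2L_k=2^{2^k}$.

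Set $\Lambda=2^{12}$ and $Q=2\Lambda\alpha+1$. Define
$$q_0=1,\qquad q_k=\min\{Q\varphi(2^k),2^{-k/2}\}\quad(k\ge1),\qquad\mu_\ell=\sum_{k\ge0}(q_k-q_{k+1})\,\mu_{k,\ell}.$$
The measure $\mu_\ell$ is generating because $q_1<1$, and by Theorem \ref{theo:convergence} its hitting measure is $\nu$. We sample the walk from independent triples $(\kappa_i,u_i,v_i)$, where $\P(\kappa_i\ge k)=q_k$ and $g_i=u_iv_i$ is a step of type $\kappa_i$. We have $\E\kappa_i<3$, and infinitely many types have positive probability. Note that
\begin{equation}\label{eq:samelaw}
\text{given }\kappa_1=k,\text{ the limit point }\xi\text{ has law }\mu_{k,\ell}*\nu=\nu.
\end{equation}

\subsection{Codes of paths}
Given $g\in\F$ and $\zeta\in\partial\F$, write $g=g'a$, where $g'$ is the longest common prefix of $g$ and $\zeta$. We call $a$ the \emph{deviation} of $g$ from $\zeta$. It is the suffix of $g$ which cancels in the product of $g$ with $g^{-1}\zeta$.

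Fix a table $\ell$ and a point $\xi\in\partial\F$. A \emph{path} of length $n\ge1$ is a sequence $(u_i,v_i)_{i\le n}$ with $|u_i|=L_{k_i}$ for some $k_i\ge0$, and $|v_i|=\ell(u_i)$. Its vertices are $x_0=e$ and $x_i=x_{i-1}u_iv_i$. Its \emph{code} is the sequence $(k_i,a_i,b_i)_{i\le n}$, where $a_i$ is the deviation of $u_i$ from $x_{i-1}^{-1}\xi$, and $b_i$ is the deviation of $v_i$ from $(x_{i-1}u_i)^{-1}\xi$.

A path can be reconstructed from its code and from $\xi$. Indeed, $u_i$ consists of the first $L_{k_i}-|a_i|$ letters of $x_{i-1}^{-1}\xi$ followed by $a_i$. After looking up $\ell(u_i)$, we obtain $v_i$ in the same way. This procedure consults the table only at $u_1,u_2,\ldots$, in that order.

Let $\beta(x)=2(x\cdot\xi)_e-|x|$ be the height of $x$ in the direction of $\xi$. An edge of the tree traversed towards $\xi$ raises $\beta$ by $1$ and does not increase the distance to the ray $[e,\xi)$. Any other edge lowers $\beta$ by $1$. Hence
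\begin{align}
\beta(x_i)-\beta(x_{i-1})&=L_{k_i}+\ell(u_i)-2|a_i|-2|b_i|,\label{eq:height}\\
d(x_m,[e,\xi))&\le\sum_{i\le m}(|a_i|+|b_i|).\label{eq:distance}
\end{align}

\begin{definition}
A code of length $n$, or a path with that code, is \emph{admissible} if for all $1\le m\le n$
\begin{equation}\label{eq:admissible}
\sum_{i=2}^mk_i+\sum_{i=1}^m(|a_i|+|b_i|)\le100m\qquad\text{and}\qquad\max_{i\le m}2^{k_i}\ge\Lambda m.
\end{equation}
We denote by $\mathcal R_k(\xi,\ell)$ the set of endpoints of admissible paths with $k_1=k$.
\end{definition}

Initial segments of admissible paths are admissible. For a given $k_1$ there are at most $2^{303n}$ admissible codes of length $n$: at most $2^{103n}$ choices for the remaining types and the lengths of the deviations, and at most $4^{100n}$ for their letters.

\begin{lemma}\label{lemma:typical}
For every sufficiently large type $k$ of positive probability, and every table $\ell$,
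$$\P\big(w_n\in\mathcal R_k(\xi,\ell)\text{ for all }n\ge1\ \big|\ \kappa_1=k\big)\ge0.9.$$
\end{lemma}
\begin{proof}
Let $(\kappa_i,a_i,b_i)$ be the code of the sample path with respect to its limit point. Given $\kappa_i,u_i,v_i$, the point $w_i^{-1}\xi$ has law $\nu$. Given $\kappa_i,u_i$, the point $v_iw_i^{-1}\xi$ has law $\sigma_{\ell(u_i)}*\nu=\nu$. So, given $\kappa_i$, each of the events $|a_i|\ge r$ and $|b_i|\ge r$ has probability at most $3^{-r}$, and $|a_i|+|b_i|$ has conditional mean at most $1$.

The sequence $c_i=\kappa_i+|a_i|+|b_i|$, $i\ge2$, is stationary, is independent of $\kappa_1$, and has mean at most $4$. By the maximal ergodic inequality, $\sum_{i=2}^mc_i\le100(m-1)$ for all $m$ with probability at least $0.96$. Given $\kappa_1$, we have $|a_1|+|b_1|\le100$ with probability at least $0.99$. Thus the first condition in \eqref{eq:admissible} holds for all $m$ with conditional probability at least $0.95$.

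For the second condition, let $n_j=2^{j-1}/\Lambda$ with $j\ge14$. The probability that $\kappa_i<j$ for all $2\le i\le n_j$ is at most
$$e^{1-q_jn_j}\le e^{1-\alpha y_j}+e^{1-2^{j/2}/(2\Lambda)},$$
which is summable in $j$. So almost surely, for all large $j$ and all $n_j\le m\le n_{j+1}$, we have $\max_{2\le i\le m}2^{\kappa_i}\ge2^j\ge\Lambda m$. The law of the types does not depend on $\ell$, and when $\kappa_1=k$ the second condition is automatic for $m\le2^k/\Lambda$. Hence it holds for all $m$ with conditional probability at least $0.95$, once $k$ is large.
\end{proof}

\subsection{Admissible paths which do not meet}
Let $\Xi_k$ be the set of $\xi\in\partial\F$ such that, for every $K\ge k$, the subwords of $\xi$ of length $L_K/2$ which follow its prefixes of lengths $0,1,\ldots,L_K^2$ are pairwise distinct. Revealing the letters one at a time, we see that two given such subwords coincide with probability at most $3^{-L_K/2}$, even if they overlap. Therefore $\nu(\Xi_k)\to1$ as $k\to\infty$.

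We now choose the table at random, with independent uniformly distributed entries.

\begin{lemma}\label{lemma:disjoint}
Let $k\ge2$ and $\xi\in\Xi_k$, and let $k',k''\ge k$ be distinct. The probability over $\ell$ that $\mathcal R_{k'}(\xi,\ell)$ meets $\mathcal R_{k''}(\xi,\ell)$ is at most $2^{-2^{k-2}}$.
\end{lemma}
\begin{proof}
Consider a pair of admissible codes whose first types are $k'$ and $k''$. Let $K$ be the largest type in either code. Order the pair, by any fixed rule, so that the second code contains the type $K$, and use primes for the data of the second code. Let $n,n'$ be the two lengths, let $N=\max\{n,n'\}$, and let $s$ be the last index with $k'_s=K$. By \eqref{eq:admissible},
\begin{equation}\label{eq:big}
2^K\ge\max\{2^k,\Lambda N\},\qquad\text{and in particular}\qquad L_K\ge1000N.
\end{equation}
We say that the pair has a \emph{fresh collision} if both codes come from paths, these paths have the same endpoint, and $u'_s$ differs from all of $u_1,\ldots,u_n,u'_1,\ldots,u'_{s-1}$.

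We first bound the probability of a fresh collision. Reconstruct the first path, and then the second up to the word $u'_s$, revealing entries of $\ell$ only when they are needed. If the reconstruction fails, or if $\ell(u'_s)$ has already been revealed, there is no fresh collision. Otherwise $x_n$ and $x'_{s-1}$ are known, and $\ell(u'_s)$ is conditionally uniform on $L_K$ values. By \eqref{eq:height}, the equality $x_n=x'_{n'}$ would imply
$$\ell(u'_s)+\sum_{i>s}\big(L_{k'_i}+\ell(u'_i)\big)=\beta(x_n)-\beta(x'_{s-1})-L_K+2\sum_{i\ge s}(|a'_i|+|b'_i|).$$
The right side is known. The sum on the left lies in $[0,2NL_{K-1})$, since the types after $s$ are smaller than $K$. So at most $2NL_{K-1}$ values of $\ell(u'_s)$ are possible. Using \eqref{eq:big}, the probability of a fresh collision is at most
$$\frac{2NL_{K-1}}{L_K}=\frac{N}{L_{K-1}}=2N\cdot2^{-2^{K-1}}\le2N\cdot2^{-2^{k-2}}\,2^{-1024N}.$$
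There are at most $2N\cdot2^{606N}$ pairs with a given $N$, and $\sum_{N\ge1}4N^22^{-418N}<1$. So the probability that some pair has a fresh collision is at most $2^{-2^{k-2}}$.

It remains to show that some pair has a fresh collision whenever the two sets meet. Take admissible paths with first types $k'$ and $k''$ and the same endpoint, with $n+n'$ minimal, and use the notation above. Suppose that the word $u=u'_s$ also equals $u_i$ for some $i\le n$, or $u'_i$ for some $i<s$. That step has type $K$ as well. Let $z$ be the vertex at which it starts, and let $z'=x'_{s-1}$.

We claim that $z=z'$. Split $u=u^{(1)}u^{(2)}u^{(3)}$ into words of lengths $L_K/4$, $L_K/2$ and $L_K/4$. By \eqref{eq:distance}, \eqref{eq:admissible} and \eqref{eq:big}, the vertex $z$ is within distance $L_K/4$ of $[e,\xi)$, and the deviation of $u$ from $z^{-1}\xi$ has length at most $L_K/4$. Hence $zu^{(1)}$ is a prefix of $\xi$, and it is followed in $\xi$ by $u^{(2)}$. The length of this prefix is at most $2NL_K\le L_K^2$. The same holds for $z'u^{(1)}$. Since $\xi\in\Xi_k$, the two prefixes coincide, which proves the claim.

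If $u=u'_i$ with $i<s$, then \eqref{eq:height} gives $\beta(z')-\beta(z)\ge L_K-200N>0$, a contradiction. So $u=u_i$ and $x_{i-1}=x'_{s-1}$. If $i,s\ge2$, this contradicts the minimality of $n+n'$. If $i=s=1$, it contradicts $k'\ne k''$. In the remaining case one of the paths is at $e$ at some time $m\ge1$. But by \eqref{eq:height} and \eqref{eq:admissible}, its height at that time is at least $2^{\Lambda m-1}-200m>0$. Therefore the collision is fresh.
\end{proof}

\subsection{The Poisson boundary of the walk}

\begin{proof}[Proof of Theorem \ref{theo:sharp}]
Take two distinct large types $k',k''$ of positive probability. By Lemma \ref{lemma:disjoint} and Fubini's theorem, there is a table $\ell$ for which the set
$$\Xi=\{\zeta\in\partial\F:\mathcal R_{k'}(\zeta,\ell)\cap\mathcal R_{k''}(\zeta,\ell)=\emptyset\}$$
has $\nu(\Xi)\ge0.9$. Fix this table. For the walk driven by $\mu_\ell$, with $\xi=\lim w_n$, consider the event
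$$E=\{\xi\in\Xi\text{ and }w_n\in\mathcal R_{k'}(\xi,\ell)\text{ for all large }n\}.$$
It depends only on the path $(w_n)$, and it is invariant. By Lemma \ref{lemma:typical} and \eqref{eq:samelaw},
$$\P(E\mid\kappa_1=k')\ge0.8\qquad\text{and}\qquad\P(E\mid\kappa_1=k'')\le0.1.$$
If $E$ agreed almost surely with $\{\xi\in Y\}$ for some $Y\subset\partial\F$, then by \eqref{eq:samelaw} both probabilities would equal $\nu(Y)$. Hence $(\partial\F,\nu)$ is not the Poisson boundary of $\mu_\ell$.

To obtain the tail bounds, let
$$\mu=\Big(1-\frac1{2Q}\Big)\delta_e+\frac1{2Q}\,\mu_\ell.$$
This measure is generating, and it has the same stationary measure and the same harmonic functions as $\mu_\ell$. So $(\partial\F,\nu)$ is not its Poisson boundary either. Let $t$ be large, with $2^{k-1}\le t<2^k$, and write $s=e^t$. A step of type less than $k$ has length less than $2^t\le s/10$, so
$$\mu\{|g|>s/10\}\le\frac{q_k}{2Q}\le\frac{\varphi(t)}2.$$
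This gives the first bound. There are at most $2\cdot3^{s/10}$ elements with $|g|\le s/10$, and those among them with $\mu(g)<e^{-s}$ have total mass at most $2\cdot3^{s/10}e^{-s}\le e^{-s/2}$. Finally, $\varphi(t)\ge y_k/(2t)\ge1/t$ for large $t$, so $e^{-s/2}\le\varphi(t)/2$. This gives the second bound.
\end{proof}

\section{Applications}\label{sect:applications}

Throughout this section, $G$ is a non-elementary, minimal convergence group on a compact metrizable space $M$. By Theorem \ref{theo:wpd}, the same statements hold for a non-elementary action on a hyperbolic space $X$ with a WPD element, with $\partial X$ in place of $M$.

\subsection{Control along a sequence of scales}
Condition \eqref{eq:test} can be verified from bounds on the tail at arbitrarily sparse scales. Let
$$T_\mu(k)=1-\max\{\mu(A):A\subset G,\ \#A\le k\}.$$

\begin{corollary}\label{cor:scales}
If $\mu$ is generating and $\liminf_{k\to\infty}T_\mu(k)\log\log k<\infty$, then $(M,\nu)$ is the Poisson boundary of $(G,\mu)$.
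\end{corollary}
\begin{proof}
List $\supp\mu$ in order of non-increasing weight. Let $Z(g)$ be the logarithm of the position of $g$ in the list, and let $Z=\infty$ off the support. This function is temperate, and $\varphi(t)=\mu\{Z>e^t\}$ satisfies $\varphi(\log\log k)=T_\mu(k)$. So there are $C$ and $t_j\to\infty$ with $t_j\varphi(t_j)\le C$. On each interval $[t_j,2t_j]$ we have $t\varphi(t)\le2C$, and \eqref{eq:test} follows.
\end{proof}

\subsection{Generic measures}
Give the set of probability measures on $G$ the total variation metric. Measures of finite entropy form a meagre subset, since the sublevel sets of the entropy are closed and have empty interior. In contrast, we have the following.

\begin{corollary}
There is a dense $G_\delta$ set of probability measures $\mu$ on $G$ which are generating and for which $(M,\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{corollary}
\begin{proof}
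For $N\ge3$, let $O_N$ be the set of measures such that $T_\mu(k)\log\log k<1$ for some $k\ge N$. It is open, and it is dense because it contains the finitely supported measures. The fully supported measures form a dense $G_\delta$ set. By Baire's theorem so does its intersection with all the $O_N$, and Corollary \ref{cor:scales} applies to every measure in that intersection.
\end{proof}

\end{document}
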